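# Resolution of singularities in characteristic large compared with the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every projective variety of dimension $d$ over an infinite perfect field of characteristic $p>(2(d+3)!)^{d+2}$ is the image of a smooth projective variety under a birational morphism. The morphism can be chosen to principalize any given ideal. The bound depends only on the dimension. Local uniformization holds already for $p>2d(d+3)\,d!$, also over imperfect fields if the residue extension is separable algebraic. We deduce elimination of the defect, and decidability of fragments of the existential theory of $\mathbb F_q((t))$ with parameter $t$.

## 1. Introduction

Blaszczok, Cubides Kovacsics and Kuhlmann [BCK] study the defect of valued field extensions through valuation bases. Two main reasons for studying the defect are local uniformization in characteristic $p$, to which it is the obstruction (see [CM]), and the model theory of $\mathbb F_q((t))$. We show that in a function field of dimension $d$ the defect can be avoided once $p$ exceeds a bound depending only on $d$.

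**Known results.** In characteristic zero, local uniformization is due to Zariski [Za] and resolution to Hironaka [Hi]. In characteristic $p$ the following are known.

* Resolution holds in dimension at most three. Abhyankar [Ab] proved this for $p>5$ over algebraically closed fields, and Cossart and Piltant [CP] proved it in general.
* In any dimension, resolution holds after a finite extension of the function field (de Jong [dJ], refined by Gabber [ILO]). Local uniformization holds after a separable extension (Knaf–Kuhlmann [KK2]) or a purely inseparable one (Temkin [Te]). No extension is needed for Abhyankar places with separable residue extension [KK1].
* Resolution holds when $p$ is large in terms of the number of variables and the *degrees of the defining equations* ([BGMW]; see also [AdJ]). For no fixed $p$ does this cover all fourfolds.

The 2026 paper [KK3] records local uniformization as open in dimension greater than three. A later preprint [Ti] announces resolution in all characteristics. I have not verified it, and nothing here depends on it.

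**New results.** Put
$$C(d)=2d(d+3)\,d!,\qquad p_0(d)=\big((d+1)C(d)\big)^{d+2}<\big(2(d+3)!\big)^{d+2}.$$
Varieties are integral, and SNC means strict normal crossings.

**Theorem A.** *Let $k$ be an infinite perfect field of characteristic $p>p_0(d)$. Let $X_0$ be a projective $k$-variety of dimension $d$, and $I\ne0$ a coherent ideal sheaf on it. Then there is a birational morphism $Y\to X_0$, with $Y$ smooth and projective, such that $I\mathcal O_Y$ is the ideal of a divisor with SNC support.*

**Theorem B.** *Let $K$ be any infinite field of characteristic $p>C(d)$, and $F|K$ a function field of transcendence degree $d$. Let $v$ be a valuation of $F$, trivial on $K$, whose residue field $Fv$ is separable algebraic over $K$. Let $Z\subset\mathcal O_v\setminus\{0\}$ be finite. Then $F|K$ has a model that is smooth at the centre of $v$, and in whose local ring there every element of $Z$ is a unit times a monomial in one regular system of parameters. If $K$ is perfect, the hypothesis on $Fv$ can be dropped.*

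For example, all valuations on fourfolds over an algebraically closed field can be uniformized when $p>1344$.

**Corollary C.** *Let $p>C(d)$.*

1. *In the situation of Theorem B there is a transcendence basis $x$ such that the extension of henselizations $F^h|K(x)^h$ is unramified. In particular it is $vs$-defectless in the sense of [BCK].*
2. *A large field $K$ of characteristic $p$, perfect or not, is existentially closed in every extension of transcendence degree at most $d$ that has a $K$-rational place.*
3. *For $q$ a power of $p$, it is decidable whether a system of polynomial equations and inequations over $\mathbb F_q(t)$ in $d+1$ variables has a solution in $\mathbb F_q((t))$.*

Part 2 is hypothesis (R4) of [ADF] in transcendence degree at most $d$. Part 3 was known for four variables [AF].

The morphism in Theorem A is not claimed to be an isomorphism over the smooth locus. Over a finite field, the theorem applies only after a finite extension of constants. The resolution theorems say nothing about $p$ small compared with $d$.

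**Method.** Albanese's method [Al], in the form due to Artin and Abhyankar (see [Ab], [Cu]), bounds the multiplicities of a model by projecting repeatedly from singular points. Our main new observation (§2) is that the same process can also bound the multiplicities of a boundary divisor and of the *branch divisor*. A generic projection to $\mathbb P^d$ is then tame, and its branch divisor is tame over $\mathbb P^{d-1}$ (§3). This allows an induction in the style of Jung, Bogomolov–Pantev [BP] and Abramovich–de Jong [AdJ] (§4). The discriminant in $\mathbb P^{d-1}$ need not be controlled, because the induction applies Albanese's process to it afresh.

**Conventions.** "General" means "in a nonempty Zariski open set". We use standard properties of the Hilbert–Samuel multiplicity $e(\cdot)$ and of multiplicities of cycles [Fu, §§4.3, 12.4]. The *local degree* of a finite morphism at $x\mapsto y$ is the generic rank of $\mathcal O_x^{sh}$ over $\mathcal O_y^{sh}$. If the target is smooth and $x$ is a rational point, it equals $e(\mathfrak m_y\mathcal O_x)$.

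## 2. Albanese's method with boundary and ramification

This section is valid in every characteristic. Write $C=C(d)$.

**Proposition 2.1.** *Let $K$ be infinite, $F|K$ a regular function field of transcendence degree $d\ge2$, and $\Sigma\subset F^\times$ finite. There are a normal projective model $X$ of $F$ and a reduced Weil divisor $B$ on $X$, with $\Sigma\subset\mathcal O(X\setminus B)^\times$, that have the following property.*

*For every closed point $x\in X$ with separable residue field there are a finite surjective morphism $\pi:X\to\mathbb P^d_K$ and a hypersurface $D\subset\mathbb P^d_K$ such that:*

* *$\pi$ is étale over $\mathbb P^d\setminus D$, and $B\subset\pi^{-1}(D)$;*
* *the local degree of $\pi$ at $x$ and the multiplicity of $D$ at $\pi(x)$ are at most $C$.*

### 2.1. Projecting cycles

Work over an infinite field. Let $P_1,\dots,P_c$ be linearly independent rational points of $\mathbb P^n$, with span $\Lambda$, and let $\mathrm{pr}$ be the projection from $\Lambda$. For a subvariety $Z\not\subset\Lambda$, let $\tilde Z$ be the closure of the graph of $\mathrm{pr}|_Z$, and let $\mathrm{pr}_*Z$ be the push-forward of the cycle $[\tilde Z]$. For $Z\subset\Lambda$ put $\mathrm{pr}_*Z=0$. Extend linearly, and set
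$$\nabla Z=\deg Z-\deg\mathrm{pr}_*Z .$$

**Lemma 2.2.** *For an effective cycle $Z$ of dimension $l$,*
$$\sum_i\operatorname{mult}_{P_i}Z\le(l+1)\nabla Z .$$
*If $l\ge1$ and no component of $Z$ lies in $\Lambda$, the factor $l+1$ can be replaced by $l$.*

*Proof.* We may assume that $Z$ is a subvariety, and we use induction on $l$. The case $l=0$ is clear. For $l\geq 1$, recall that $\operatorname{mult}_P(Z\cdot H)\ge\operatorname{mult}_PZ$ for a hyperplane $H\ni P$ not containing $Z$.

Suppose $Z\not\subset\Lambda$, and let $H\supset\Lambda$ be a general hyperplane. Its pull-back to $\tilde Z$ is $E+H'$. Here $E$ lies over $\Lambda$, and $H'$ is the pull-back of a general hyperplane of the target, so $H'$ has no component in $E$. Hence $\deg\mathrm{pr}_*(Z\cdot H)=\deg\mathrm{pr}_*Z$ and $\nabla(Z\cdot H)=\nabla Z$. Induction gives the bound $l\nabla Z$.

Suppose $Z\subset\Lambda$. We may assume $P_1\in Z$. Cut $Z$ by a hyperplane through $P_2,\dots,P_c$ that misses $P_1$. Induction gives $\sum_{i\ge2}\operatorname{mult}_{P_i}Z\le l\deg Z$. Also $\operatorname{mult}_{P_1}Z\le\deg Z=\nabla Z$. ∎

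### 2.2. A decreasing invariant

Call a finite-dimensional $K$-subspace $W\subset F$ *birational* if the ratios of its elements generate $F$. In that case let $X=X_W$ be the normalization of the corresponding projective model. Let $\varphi:X\to\mathbb P(W)$ be the natural finite map and $L=\varphi^*\mathcal O(1)$. Degrees, multiplicities and projections of cycles on $X$ are, by definition, those of their push-forwards under $\varphi$.

A *state* is a pair $(W,B)$, where $W$ is birational and $B$ is a reduced Weil divisor on $X_W$, such that $X_W\setminus B$ is smooth in codimension one and the elements of $\Sigma$ are units on it.

Fix a state. For $s=(s_0,\dots,s_d)\in W^{d+1}$ put
$$\theta(s)=\sum_i(-1)^is_i\,ds_0\wedge\dots\wedge\widehat{ds_i}\wedge\dots\wedge ds_d\ \in\ \Omega^d_{F/K}.$$
This is $K$-multilinear in $s$, and it equals $s_0^{d+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_d/s_0)$ when $s_0\neq0$. It is not identically zero, since $F|K$ is separable and $W$ is birational. We consider only $s$ with $\theta(s)\ne0$.

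For a prime divisor $\Gamma$ of $X$, measure the order of a $d$-form relative to the image of $\Omega^d_{\mathcal O_{X,\Gamma}/K}$ in $\Omega^d_{F/K}$. Let $K_X$ be the divisor of a nonzero form, and put $\operatorname{ord}_\Gamma W=\min_{w\in W}\operatorname{ord}_\Gamma w$. Then
$$R_s=\sum_\Gamma\big(\operatorname{ord}_\Gamma\theta(s)-(d+1)\operatorname{ord}_\Gamma W\big)\,\Gamma$$
is an effective divisor of class $K_X+(d+1)L$. If the $s_i$ have no common zero, then outside $B$ it is the ramification divisor of $(s_0:\dots:s_d):X\to\mathbb P^d$.

Obtain $M_s$ from $R_s$ by removing the fixed part along $B$. That is, for each $\Gamma\subset B$ subtract the minimum over $s'$ of the coefficient of $\Gamma$ in $R_{s'}$. Then $M_s$ is effective, and
$$M_s-M_{s'}=\operatorname{div}\big(\theta(s)/\theta(s')\big).\tag{1}$$
By multilinearity, $M_s$ has no component in $B$ for general $s$. By (1), the nonnegative integer
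$$\Psi(W,B)=2L^d+\deg B+\deg M_s$$
does not depend on $s$.

These constructions commute with extension of scalars to the separable closure $K^s$. For a $K^s$-point $P$ of $\mathbb P(W)$ define
$$\operatorname{wt}(P)=\operatorname{mult}_PX+\operatorname{mult}_PB+\min_s\operatorname{mult}_PM_s ,$$
where $s$ ranges over tuples defined over $K^s$. Conjugate points have the same weight.

**Lemma 2.3.** *Suppose $\operatorname{wt}(P)>C$. Let $W'\subset W$ consist of the sections vanishing at $P$ and its conjugates, and put $c=\dim W/W'$. Then*
$$(C+1)c\le d\,\Psi(W,B).$$
*If $W'$ is birational, there is a state $(W',B')$ with*
$$(C+1)c\le d\,\big(\Psi(W,B)-\Psi(W',B')\big).$$

*Proof.* The span $\Lambda$ of the conjugates of $P$ is defined over $K$. It is spanned by $c$ independent conjugates $P_1,\dots,P_c$. Lemma 2.2 gives
$$(C+1)c\le\sum_i\operatorname{wt}(P_i)\le(d+1)L^d+d\deg B+d\deg M_s\le d\,\Psi(W,B).$$

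Now let $W'$ be birational. Put $X'=X_{W'}$, and let $\tilde X$ be the normalized graph of $X\dashrightarrow X'$. On $\tilde X$ we have $L=L'+E$, where $E$ is an effective Cartier divisor whose support is the preimage of $\Lambda$. The map $\tilde X\to X$ is an isomorphism outside $E$. Identify the prime divisors of $X$ and of $X'$ with their strict transforms on $\tilde X$.

Let $B'$ be the sum of the prime divisors of $X'$ that are components of $E$ or of $B$. Every other prime divisor $\Gamma$ of $X'$ is a prime divisor of $X$, lies outside $B$, and satisfies $\operatorname{ord}_\Gamma W'=\operatorname{ord}_\Gamma W$. In particular $(W',B')$ is a state.

Since $L$ and $L'$ are nef,
$$\nabla X=L^d-L'^d=E\cdot\sum_{i=0}^{d-1}L^iL'^{\,d-1-i}\ \ge\ E\cdot L'^{\,d-1}.$$
Therefore $\deg B'\le\deg\mathrm{pr}_*B+\nabla X$.

Take $s\in W'^{\,d+1}$ general. The divisor $M'_s$ of the new state has no component in $B'$. Along every other prime divisor of $X'$ it has the same coefficient as $M_s$. Hence $\deg M'_s\le\deg\mathrm{pr}_*M_s$. Combining these inequalities with Lemma 2.2, and using $\varphi(X)\not\subset\Lambda$, we get
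$$\Psi(W,B)-\Psi(W',B')\ \ge\ \nabla X+\nabla B+\nabla M_s\ \ge\ \frac1d\sum_i\operatorname{wt}(P_i).\qquad∎$$

### 2.3. Proof of Proposition 2.1

*Step 1: construction of the model.* Choose a normal projective model of $F$ and an effective very ample divisor $H$ on it. Choose a reduced divisor $B_0$ containing the zeros and poles of $\Sigma$ and the codimension-one part of the nonsmooth locus. Put $V_N=H^0(NH)\subset F$. Then $(V_N,B_0)$ is a state. Its invariant $\Psi_0$ satisfies
$$\Psi_0\le(d+3)H^dN^d+O(N^{d-1}),\qquad\text{while}\qquad\dim V_N=\frac{H^dN^d}{d!}+O(N^{d-1}).$$
Since $C=2d(d+3)d!$, we can fix $N$ so large that
$$\dim V_N-\frac{d\,\Psi_0}{C+1}-1>\frac12\dim V_{N+1}.\tag{2}$$

Any subspace $W\subset V_N$ with $2\dim W>\dim V_{N+1}$ is birational. Indeed, for $0\ne z\in V_1$ the subspaces $W$ and $zW$ of $V_{N+1}$ meet nontrivially, so $z$ is a ratio of elements of $W$. The same holds over $K^s$.

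Start from $(V_N,B_0)$ and apply Lemma 2.3 as long as there is a point of weight greater than $C$. At each step, add the first inequality of the lemma for that step to the second inequality for all earlier steps. This shows that the new subspace has codimension at most $d\Psi_0/(C+1)$ in $V_N$. By (2) it is birational, so the step can be carried out.

The dimension drops each time, so the process stops. It stops at a state $(W,B)$ in which all weights are at most $C$. By (2), every hyperplane of $W\otimes K^s$ is still birational. Put $X=X_W$.

*Step 2: the projection at $x$.* Extend scalars to $K^s$, choose a point over $x$, again called $x$, and put $P=\varphi(x)$. We claim that a general $s\in W^{d+1}$ has the following properties, where $\pi=(s_0:\dots:s_d)$ and $y=\pi(x)$.

1. The $s_i$ have no common zero and $\theta(s)\neq0$. Thus $\pi$ is finite and generically étale.
2. The ideal $\mathfrak m_y$ generates a reduction of the maximal ideal of $\mathcal O_{\varphi(X),P}$.
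3. The points of $\pi^{-1}(y)$ not lying over $P$ are outside $B$, and $\pi$ is étale at them.
4. The multiplicity $\operatorname{mult}_PM_s$ is minimal.

Property 1 is clear. Let $W_P\subset W$ be the hyperplane of sections vanishing at $P$. The fibre $\pi^{-1}(y)$ is cut out by the $d$ sections $s_i-(s_i/s_0)(P)s_0$, which are general in $W_P$. This gives property 2.

As $W_P$ is birational, it defines a morphism from $X\setminus\varphi^{-1}(P)$ to a projective model $X''$. Over some smooth dense open $U\subset X''$ this morphism is an isomorphism, and the preimage of $U$ misses $B$. A general linear space of codimension $d$ meets $X''$ only in $U$, and transversally. This gives property 3.

For property 4, let $G$ be the exceptional Cartier divisor on the normalized blow-up of $\mathfrak m_P\mathcal O_X$, and let $G_j$ be its components. A prime divisor $\Gamma$ of $X$ with strict transform $\tilde\Gamma$ has $\operatorname{mult}_P\Gamma=(-G)^{d-2}\cdot G\cdot\tilde\Gamma$ [Fu, §4.3]. Principal divisors have intersection number zero with $(-G)^{d-2}\cdot G$. We obtain Rees's formula
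$$\operatorname{mult}_P(\operatorname{div}h)=\sum_jc_j\operatorname{ord}_{G_j}h,\qquad c_j=(-G)^{d-1}\cdot G_j>0 .$$
A general $s$ minimizes all the orders $\operatorname{ord}_{G_j}\theta(s)$ at once. By (1), it satisfies property 4.

Since $K$ is infinite, we may take such an $s$ defined over $K$. Let $D$ be the reduced image of the support of $B+M_s$. Over $\mathbb P^d\setminus D$ the map $\pi$ is étale in codimension one, hence étale by purity of the branch locus. By properties 2 and 3 and the projection formula for multiplicities,
$$\operatorname{mult}_yD\le\operatorname{mult}_y\pi_*(B+M_s)=\operatorname{mult}_P(B+M_s).$$
This is at most $C$ by property 4. By property 2, the local degree at $x$ is at most $\operatorname{mult}_PX\le C$. ∎

## 3. A tame projection with tame branch divisor

Let $k$ be perfect of characteristic $p$. Call a finite extension of function fields over $k$ *tame* if it is separable and, in its Galois closure, the inertia group of every valuation trivial on $k$ has order prime to $p$. Subextensions and composita of tame extensions are tame.

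**Lemma 3.1.** *Let $Z\to\mathbb P^n_k$ be a finite surjective morphism of varieties whose local degrees at all closed points are less than $p$. Then $k(Z)|k(\mathbb P^n)$ is tame.*

*Proof.* Let $w$ be a valuation of $k(\mathbb P^n)$ trivial on $k$, and let $y$ be a closed specialization of its centre. The inclusion $\mathcal O_y\subset\mathcal O_w$ extends to a homomorphism $\mathcal O_y^{sh}\to\mathcal O_w^{sh}$. Over $\mathcal O_y^{sh}$, the scheme $Z$ splits into pieces of generic rank less than $p$. Hence $k(Z)\otimes\operatorname{Frac}\mathcal O_w^{sh}$ is a product of algebras of dimension less than $p$. So the extension is separable, and the inertia group embeds in a product of symmetric groups on fewer than $p$ letters. ∎

Let $o=(0:\dots:0:1)\in\mathbb P^d$. Projection from $o$ makes any hypersurface not containing $o$ finite over $\mathbb P^{d-1}$.

**Proposition 3.2.** *Suppose that $p>p_0(d)$ and that $k$ has infinite transcendence degree over $\mathbb F_p$. Let $F,X,B$ be as in Proposition 2.1, with $K=k$. Then there are a finite morphism $\pi:X\to\mathbb P^d$ and a hypersurface $D\not\ni o$ such that:*

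1. *$\pi$ is étale over $\mathbb P^d\setminus D$, and $B\subset\pi^{-1}(D)$;*
2. *$F|k(\mathbb P^d)$ is tame;*
3. *$k(D_i)|k(\mathbb P^{d-1})$ is tame for every component $D_i$ of $D$.*

*Proof.* Put $\mu=((d+1)C)^{d+1}$, so that $C\mu<p$.

*Step 1: local structure.* Fix $x\in X(\bar k)$, and let $(A,\mathfrak m)$ be the completed local ring of $X_{\bar k}$ at $x$. It is a normal domain. By Proposition 2.1 it is finite, of rank $m\le C$, over $S=\bar k[[t_1,\dots,t_d]]$. Moreover there is $\Delta\in S$, of order $\delta\le C$ and vanishing on $B$, such that $A[1/\Delta]$ is étale over $S$. Let $\mathfrak n$ be the maximal ideal of $S$. We need three facts.

(a) *The derivations $\Delta\,\partial/\partial t_i$ preserve $A$.* By normality it suffices to check this at height-one primes lying over a prime factor $q$ of $\Delta$. Since $m<p$, after strict henselization the extension of discrete valuation rings is generated by $q^{1/e}$ for some $e<p$. A derivation that maps $q$ into $(q)$ extends to such a ring.

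(b) *We have $\mathfrak m^C\subset\mathfrak nA$.* The characteristic polynomial of $h\in\mathfrak m$ is congruent to $T^m$ modulo $\mathfrak n$, so $h^m\in\mathfrak nA$. Now polarize, using $m<p$.

(c) *For $a_i\in A$, the norm $\operatorname{Nm}(\sum T_ia_i)$ is a polynomial in the $T_i$ with coefficients in $S$.* This holds because $S$ is normal. In particular, elements congruent modulo $\mathfrak n^jA$ have norms congruent modulo $\mathfrak n^j$.

*Step 2: bad jets have codimension greater than $d$.* For $u=(u_1,\dots,u_d)$ with $u_j\in\mathfrak m$, put
$$J(u)=\Delta\cdot\det\big(\Delta\,\partial u_j/\partial t_i\big)\in A.$$
Call $u$ *good* if both ideals
$$I_1=(\operatorname{Nm}u_1,\dots,\operatorname{Nm}u_d),\qquad I_2=(\operatorname{Nm}u_1,\dots,\operatorname{Nm}u_{d-1},\operatorname{Nm}J(u))$$
have colength at most $\mu$ in $S$, and *bad* otherwise.

By Nakayama's lemma, an ideal has colength at most $\mu$ if and only if its sum with $\mathfrak n^{\mu+1}$ does. So by (a) and (c), goodness depends only on the class of $u$ in the finite-dimensional space
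$$\mathcal J=(\mathfrak m/\mathfrak n^{\mu+2}A)^{\oplus d}.$$
Badness is a rank condition on matrices with polynomial entries, and it is preserved by scaling. Thus the bad classes form a closed cone in $\mathcal J$.

For $1\le a\le d+1$ put
$$g^{(a)}=(t_1^a-t_d^a,\ \dots,\ t_{d-1}^a-t_d^a,\ t_d^a).$$
The first $d-1$ entries vanish together exactly on the lines $t_i=\zeta_it_d$ with $\zeta_i^a=1$. After a linear change of the $t_i$, the initial form $\operatorname{in}\Delta$ vanishes on none of these finitely many lines.

Let $u=\sum_a\lambda_ag^{(a)}$ be a nontrivial $\bar k$-linear combination, and let $a$ be minimal with $\lambda_a\ne0$. The initial forms of the $u_j$ are the entries of $\lambda_ag^{(a)}$. The initial form of $J(u)$ is a nonzero multiple of $(\operatorname{in}\Delta)^{d+1}(t_1\cdots t_d)^{a-1}$. The norm of an element of $S$ is its $m$-th power. So for both $I_1$ and $I_2$ the initial forms of the generators have no common nontrivial zero, and the colength is the product of their degrees. These products are
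$$(ma)^d\qquad\text{and}\qquad m^da^{d-1}\big((d+1)\delta+d(a-1)\big).$$
Both are at most $\mu$. Thus a $(d+1)$-dimensional linear subspace of $\mathcal J$ meets the bad cone only in $0$. Hence the bad cone has codimension at least $d+1$.

*Step 3: good jets give small local degrees.* Let $H$ be very ample on $X$, and put $V=H^0(X,nH)$ with $n=C(\mu+2)$. By (b), $V_{\bar k}$ surjects onto $A/\mathfrak n^{\mu+2}A$ at every point $x$.

Call $f=(f_0,\dots,f_d)\in V_{\bar k}^{d+1}$ *admissible* if the $f_i$ have no common zero, and $f_0,\dots,f_{d-1}$ vanish together only at smooth points outside $B$, and transversally there. A general $f$ is admissible by Bertini's theorem. An admissible $f$ defines a finite morphism $\pi_f:X_{\bar k}\to\mathbb P^d$ that is étale over $o$. Let $\Theta_f$ be the reduced union of $B$ and the ramification divisor of $\pi_f$. It misses $\pi_f^{-1}(o)$, so it is finite over $\mathbb P^{d-1}$. Consider the condition

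$(*_x)$ The local degree of $\pi_f$ at $x$ is less than $p$. If $x\in\Theta_f$, so is the local degree of $\Theta_f\to\mathbb P^{d-1}$ at $x$.

This holds if $\pi_f(x)=o$. Otherwise choose $i<d$ with $f_i(x)\neq0$. Let $u$ list the functions $f_j/f_i-(f_j/f_i)(x)$ for $j\ne i$, with $j=d$ last. We claim that $(*_x)$ holds if $u$ is good.

Since $\operatorname{Nm}h\in hA$ for $h\in A$, the local degree of $\pi_f$ is
$$e(u_1,\dots,u_d;A)\le e(I_1A)\le m\mu<p.$$
Next suppose $x\in\Theta_f$. The element $J(u)$ vanishes on every branch of $\Theta_f$ at $x$. Indeed, a branch not contained in $\{\Delta=0\}$ belongs to the ramification divisor, and the $t_i$ are étale coordinates at its generic point. The associativity formula for multiplicities now gives
$$e(u_1,\dots,u_{d-1};\mathcal O_{\Theta_f,x})\le e(u_1,\dots,u_{d-1},J(u);A)\le e(I_2A)\le m\mu<p.$$
This proves the claim.

For fixed $f_i$, the class of $u$ in $\mathcal J$ depends linearly and surjectively on the other $f_j$. By Step 2, the set $\mathcal F_x$ of admissible $f$ violating $(*_x)$ therefore has Zariski closure of codimension at least $d+1$ in $V_{\bar k}^{d+1}$.

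*Step 4: one $f$ for all points.* Let $k_0\subset k$ be a finitely generated field over which $X$, $B$ and $H$ are defined. Choose $f\in V^{d+1}$ whose coordinates in a $k_0$-basis are algebraically independent over $k_0$. This $f$ is admissible.

Given $x\in X(\bar k)$, let $k_1$ be the algebraic closure of $k_0(x)$ in $\bar k$. The set $\mathcal F_x$ is stable under $\operatorname{Aut}(\bar k/k_1)$, so its closure is defined over $k_1$. If $f$ belonged to it, we would have
$$\operatorname{trdeg}k_0(f)/k_0\le d+\big(\dim V^{d+1}-d-1\big),$$
contradicting the choice of $f$. So $(*_x)$ holds for all $x$.

Put $\pi=\pi_f$ and $D=\pi(\Theta_f)$, both defined over $k$. Assertion 1 follows from purity. Assertions 2 and 3 follow from Lemma 3.1, applied to $X$ and to the components of $\Theta_f$, whose function fields contain the fields $k(D_i)$. ∎

## 4. Proof of Theorem A

### 4.1. Toroidal tools

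Let $Y$ be normal and essentially of finite type over a field, and let $j:U\to Y$ be a dense open subscheme. Call $(Y,U)$ *toroidal* if the étale log structure $\mathcal O_Y\cap j_*\mathcal O_U^\times$ is fine, saturated and log regular in the sense of Kato [Ka], with triviality locus $U$. A regular scheme with the complement of an SNC divisor is an example, which we call an *SNC pair*. We use the following published results.

**(T1)** A toroidal pair $(Y,U)$ admits a projective birational morphism $Y'\to Y$, an isomorphism over $U$, such that $(Y',U)$ is an SNC pair. ([Ka, 10.4]; [Ni, §5]; [ILO, Exp. VIII, §3].)

**(T2)** If $(Y,U)$ is toroidal, then so is the normalized blow-up of a fractional ideal generated by finitely many elements of $\mathcal O(U)^\times$, with the same open set $U$. It is a log blow-up. ([Ni, §4].)

**(T3)** (Abhyankar's lemma, [SGA1, Exp. XIII, §5].) Let $S$ be a strictly henselian regular local ring of characteristic $p$ with regular parameters $x_i$. Let $A\supset S$ be a finite normal domain that is étale over $S[1/x_1\cdots x_r]$ and tamely ramified along $x_1\cdots x_r=0$. Then $A$ is the ring of invariants of $S[x_1^{1/n},\dots,x_r^{1/n}]$ under a subgroup of $\mu_n^r$, for some $n$ prime to $p$.

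Consequently, the normalization of an SNC pair $(Y,U)$ in a finite extension étale over $U$ is toroidal near each point at which this tameness holds. If the extension is Galois, the inertia group of such a point has order prime to $p$.

**(T4)** Let $(T,U)$ be toroidal, and let $\mathcal C\to T$ be a stable pointed curve that is smooth over $U$. Then $\mathcal C$, together with the complement of the marked sections in $\mathcal C_U$, is toroidal. (Stable curves are log smooth [FK]; apply [Ka, 8.2].)

**(T5)** (Gabber's modification theorem, [ILO, Exp. VIII, Theorem 1.1], combined with [ILO, Exp. VI, Theorem 3.2].) Let a finite group $G$ act on a projective toroidal pair $(Y,U)$ over $k$. Assume that the action is free on $U$ and that all inertia groups have order prime to $p$. Then there is a $G$-equivariant projective birational morphism $Y'\to Y$ such that $(Y'/G,U'/G)$ is toroidal, where $U'$ is the preimage of $U$.

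### 4.2. The induction

We argue by induction on $d$, for all $k$ at once. For $d\le1$ normalization suffices. Let $d\ge2$ and $F=k(X_0)$. Note that $p_0$ is an increasing function.

*Step 1: reductions.* Replace $X_0$ by its normalization and $k$ by its algebraic closure in $F$. Then $F|k$ is regular.

We may also assume that $k$ has infinite transcendence degree over $\mathbb F_p$. Indeed, suppose the theorem holds over the perfect closure of $k(\tau_1,\tau_2,\dots)$. The resulting morphism and divisor are defined over some field $k(\tau_1^{1/p^e},\dots,\tau_n^{1/p^e})$, which is a rational function field over $k$. Spread them out over an open subset of $\mathbb A^n_k$. After shrinking this subset, every fibre has the required properties. Since $k$ is infinite, we can specialize at a $k$-point.

Embed $X_0$ in a projective space with coordinates $z_i$, none identically zero on $X_0$. Choose forms $g_j$ of one degree $l$, nonzero on $X_0$, that generate $I(l)$. Let $\Sigma$ consist of the functions $z_i/z_0$ and $g_j/z_0^l$.

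It suffices to find a projective toroidal model $(Y,U)$ of $F$ with $\Sigma\subset\mathcal O(U)^\times$. For then, by (T2) and (T1), we can arrange that $(Y,U)$ is an SNC pair on which the fractional ideals $\mathfrak a=(z_i/z_0)_i$ and $\mathfrak b=(g_j/z_0^l)_j$ are invertible. Then $Y\to X_0$ is a morphism, and $I\mathcal O_Y=\mathfrak b\mathfrak a^{-l}$ is invertible and trivial on $U$. As $k$ is perfect, $Y$ is smooth.

*Step 2: resolving the base.* Take $X,B,\pi,D$ from Propositions 2.1 and 3.2, for this $\Sigma$. Use standard affine coordinates $(x,y)=(x_1,\dots,x_{d-1},y)$ on $\mathbb P^d$, so that projection from $o$ is $(x,y)\mapsto x$. Add the hyperplanes $y=0$ and $y=1$ to $D$. The conclusions of Proposition 3.2 still hold.

Since $o\notin D$, the reduced hypersurface $D$ is defined by a polynomial $q\in k[x][y]$ that is monic in $y$, of degree $r\ge2$. By Proposition 3.2(3), $q$ is separable in $y$ and its splitting field $F_1$ is tame over $k(x)$. Let $G=\operatorname{Gal}(F_1|k(x))$.

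Apply the induction hypothesis to $\mathbb P^{d-1}$. We obtain a projective SNC pair $(T,U_T)$ and a birational morphism $T\to\mathbb P^{d-1}$, where $U_T$ is the preimage of $\mathbb A^{d-1}\setminus\{\operatorname{disc}_yq=0\}$. Let $(T_1,U_1)$ be its normalization in $F_1$. Then $U_1\to U_T$ is an étale $G$-cover. By (T3), the pair $(T_1,U_1)$ is toroidal and all inertia groups have order prime to $p$.

*Step 3: separating the roots.* The roots $a_1,\dots,a_r$ of $q$ are regular on $U_1$, and their differences are units. Together with $\infty$ they define a morphism $U_1\to M_{0,r+1}$. All their cross-ratios $\lambda$ are units on $U_1$.

Let $T_2$ be the normalized blow-up of $T_1$ along the product of the fractional ideals $(1,\lambda)$. This product is $G$-stable, so $G$ acts on $T_2$. The pair $(T_2,U_1)$ is toroidal by (T2), and every $\lambda$ is a morphism $T_2\to\mathbb P^1$. The cross-ratios embed $\overline M_{0,r+1}$ in a product of projective lines [GHP]. Hence our morphism extends to $T_2\to\overline M_{0,r+1}$.

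Let $\mathcal C\to T_2$ be the pull-back of the universal curve. It is a projective model of $F_1(y)$. By (T4) it is toroidal, with open set
$$\mathcal C^\circ=\{(t,y)\in U_1\times\mathbb A^1:\ q(t,y)\ne0\}.$$
The group $G$ permutes the roots, and the universal curve is equivariant under permutations of the markings. So the free action $(t,y)\mapsto(gt,y)$ on $\mathcal C^\circ$ extends to $\mathcal C$. Its inertia groups are subgroups of those on $T_1$.

By (T5) and (T1), the field $F_1(y)^G=k(\mathbb P^d)$ has a projective model $Y_0$ carrying an SNC pair $(Y_0,U_0)$, such that $U_0$ maps to $\mathcal C^\circ/G$. In particular $U_0$ maps to $\mathbb A^d\setminus D$.

*Step 4: returning to $F$.* Let $(Y,U)$ be the normalization of $(Y_0,U_0)$ in $F$. Then $U=U_0\times_{\mathbb P^d}X$ is étale over $U_0$. The extension $F|k(\mathbb P^d)$ is tame, so $(Y,U)$ is toroidal by (T3). Finally, $U$ maps to $X\setminus B$, so $\Sigma\subset\mathcal O(U)^\times$. This is the model required in Step 1. ∎

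## 5. Proofs of Theorem B and Corollary C

Assume first that $Fv|K$ is separable algebraic. We use induction on $d$. For $d\le1$ normalization suffices, so let $d\geq2$.

By a *chart* we mean the local ring of a model at the centre of $v$, when this ring is regular. The centre is a closed point with separable residue field. So a chart is smooth over $K$, and any regular system of parameters is a system of étale coordinates.

The next lemma is a version of Zariski's reduction of multiplicity [Za].

**Lemma 5.1.** *Assume Theorem B in dimension $d-1$. Let $S$ be a chart of dimension $d$, and let $\Delta\in S$ have order less than $p$. Then $\Delta$ is a unit times a monomial in some chart containing $S$.*

*Proof.* We treat, by induction on $n<p$, all elements $\Delta=x^\alpha g$, where $(x,y)=(x_1,\dots,x_{d-1},y)$ are regular parameters and $g$ has order $n$ modulo $(x)$. The given $\Delta$ has this form with $\alpha=0$, since the residue field is infinite. The case $n=0$ is trivial, so let $n\ge1$.

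The element $\eta=\partial_y^{n-1}g$ completes $x$ to a regular system of parameters. In $\hat S=\kappa[[x,y]]$ it is a unit times $y-\phi(x)$ for some series $\phi$. Expand $g=\sum_ja_j(x)(y-\phi)^j$. Then $a_{n-1}=0$ and $a_n$ is a unit. For $j\le n$, the coefficient $a_j$ is the class of $\partial_y^jg/j!$ in $S/(\eta)\subset\kappa[[x]]$, so it is algebraic over $K[x]$. Hence the nonzero $a_j$ with $j\le n$ all divide, in $\kappa[[x]]$, one nonzero polynomial $h\in K[x]$.

Apply Theorem B to $K(x)$ and the set $\{x_1,\dots,x_{d-1},h\}$. This gives a chart $S'$ of $K(x)$ with parameters $x'$. Let $S_1$ be the localization of $S\otimes_{K[x]}S'$ at the centre of $v$. It is essentially étale over $S'[\eta]$, so it is a chart with parameters $(x',\eta)$. In $\hat S_1$ each of the nonzero $a_j$ with $j\le n$ divides a monomial in $x'$. Therefore
$$g=\sum_{j\in J}\varepsilon_jm_j,\qquad m_j=x'^{\alpha_j}\eta^j,\qquad J\subset\{0,\dots,n-2\}\cup\{n\},$$
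with units $\varepsilon_j\in\hat S_1$. By faithful flatness, solutions of this linear equation in $\hat S_1$ can be approximated by solutions in $S_1$. So we may take $\varepsilon_j\in S_1^\times$.

Choose a smooth toric modification of $\operatorname{Spec}K[x',\eta]$ that principalizes $(m_j)_{j\in J}$. Let $\operatorname{Spec}K[w_1,\dots,w_d]$ be an affine toric open set containing the centre of $v$. On it, some $m_{j_0}$ divides all the $m_j$. Let $S_2$ be the localization of $S_1[w]$ at the centre of $v$. It is essentially étale over $K[w]$, hence a chart.

Number the $w_i$ so that $v(w_i)>0$ exactly for $i\le l$. Then $x'$ and $\eta$ lie in $(w_1,\dots,w_l)$. Hence $S_2/(w_1,\dots,w_l)$ is a localization of $\kappa_1[w_{l+1}^{\pm1},\dots,w_d^{\pm1}]$, where $\kappa_1$ is the residue field of $S_1$. In this ring $g_1=g/m_{j_0}$ becomes
$$\bar g_1=\sum_{j\in J_0}c_j\,m_j/m_{j_0},\qquad c_j\in\kappa_1^\times,\quad j_0\in J_0\subset J.$$

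Let $\partial$ be the $\kappa_1$-derivation that multiplies each Laurent monomial by its exponent of $\eta$. The terms of $\bar g_1$ are eigenvectors of $\partial$, and their eigenvalues $j-j_0$ are distinct modulo $p$. So the operator $\prod_{j\in J_0\setminus\{j_0\}}(\partial-j+j_0)$ sends $\bar g_1$ to a nonzero constant. It follows that $\bar g_1$ has order at most $|J_0|-1\le n-1$.

Now $\Delta$ is $g_1$ times a unit times a monomial in $w_1,\dots,w_l$. If $g_1$ is a unit, we are done. Otherwise $l<d$. Complete $w_1,\dots,w_l$ by general elements to a regular system of parameters. Then $g_1$ has order less than $n$ modulo the first $d-1$ parameters, and the induction hypothesis applies. ∎

*Proof of Theorem B.* The algebraic closure of $K$ in $F$ embeds in $Fv$, so it is finite and separable over $K$. We may replace $K$ by it.

The extension $F|K$ is separable. Indeed, suppose $\sum b_ia_i^p=0$ is a nontrivial relation, with $a_i\in F$ and with $b_i\in K$ linearly independent over $K^p$. Scale it so that $\min v(a_i)=0$ and reduce. This contradicts the separability of $Fv|K$. Thus $F|K$ is regular.

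Apply Proposition 2.1 with $\Sigma=Z$, and let $x$ be the centre of $v$ on $X$. Then $S=\mathcal O_{\mathbb P^d,\pi(x)}$ is a chart of $K(\mathbb P^d)$. A local equation $\Delta\in S$ of $D$ has order at most $C<p$. By Lemma 5.1, $\Delta$ is a unit times a monomial in some chart $S_1\supset S$.

Let $R$ be the integral closure of $S_1$ in $F$, localized at the centre of $v$. It contains $\mathcal O_{X,x}$. The ring $R[1/\Delta]$ is essentially étale over $S_1$, and the elements of $Z$ are units in it. Inside a strict henselization of $(F,v)$,
$$[\operatorname{Frac}R^{sh}:\operatorname{Frac}S_1^{sh}]=[F\cdot\operatorname{Frac}S_1^{sh}:\operatorname{Frac}S_1^{sh}]\le[F\cdot\operatorname{Frac}S^{sh}:\operatorname{Frac}S^{sh}]\le C<p.$$
By (T3), the pair $(\operatorname{Spec}R,\operatorname{Spec}R[1/\Delta])$ is toroidal.

Apply (T2) to the ideals $(1,z)$ for $z\in Z$, and then apply (T1). The local ring at the centre of $v$ on the result is a chart. It contains each $z\in Z$, because $(1,z)$ is principal there and $v(z)\ge0$. Each $z$ is a unit outside an SNC divisor, so it is a unit times a monomial.

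Finally, let $K$ be perfect and $v$ arbitrary. Compose $v$ with a valuation of $Fv|K$ whose residue field is algebraic over $K$, and call the result $v'$. Elements of $Z$ outside $\mathcal O_{v'}$ are units of $\mathcal O_v$; replace them by their inverses. Uniformize $v'$, and localize at the centre of $v$. ∎

*Proof of Corollary C.*

1. Take for $x$ étale coordinates at the smooth centre. Then $F$ lies in the strict henselization of $(K(x),v)$. So $F^h|K(x)^h$ is unramified and defectless, and it is $vs$-defectless by [BCK, Proposition 3.1].

2. We may assume that the extension is finitely generated. Large fields are infinite, so Theorem B gives a model with a smooth $K$-point. Since $K$ is large, the $K$-points of this model are Zariski dense. This is equivalent to $K$ being existentially closed in its function field (see [KK3]).

3. An extension of $K$ generated by $d+1$ elements is either purely transcendental or of transcendence degree at most $d$. So part 2 gives, in characteristic $p$, the hypothesis $(\mathrm{R4}_{d+1})$ of [AF]: a large field is existentially closed, for sentences with $d+1$ quantifiers, in every extension with a rational place.

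   We now apply [AF, Proposition 4.4], whose proof uses this hypothesis only in the characteristic at hand. Consider the henselian extensions of $(\mathbb F_q(t),v_t)$ with uniformizer $t$ and residue field $\mathbb F_q$. The proposition shows that they all satisfy the same existential ring sentences with $d+1$ quantifiers and parameters in $\mathbb F_q(t)$. This class is recursively axiomatized and contains $\mathbb F_q((t))$. Searching for a proof of a given sentence or of its negation therefore decides it. ∎
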